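\documentclass{amsart}
\usepackage{amsmath,amssymb}
\usepackage[hidelinks]{hyperref}

\newtheorem{thm}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{addendum}[thm]{Addendum}
\theoremstyle{definition}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{question}[thm]{Question}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\CP}{\mathbb{CP}^2}
\newcommand{\RP}{\mathbb{RP}}
\newcommand{\x}{\times}
\newcommand{\wt}{\widetilde}
\newcommand{\nc}[1]{\langle\!\langle #1\rangle\!\rangle}

\begin{document}

\title{A universal summand for exotic nonorientable $4$--manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct a single closed orientable $4$--manifold $Q$ such that, for every closed nonorientable $\mathrm{Pin}^+$ $4$--manifold $X$ and all large $k$, the manifold $X\#Q\#k\CP$ admits infinitely many smooth structures. Thus, up to one fixed free factor, every finitely presented group with any nontrivial orientation character is realized by an infinite exotic family. The proof combines surface bundles, cork modifications of Akbulut--Yasui, and the reflection trick.
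\end{abstract}

\maketitle

\section{Introduction}

The exotic nonorientable $4$--manifolds of Cappell--Shaneson~\cite{CS} and Kreck~\cite{Kreck84} are detected by bordism invariants. Such invariants place no restriction on the fundamental group: Torres~\cite{Torres} produced an exotic pair for every finitely presented group with a subgroup of index two. On the other hand, they separate at most two smooth structures on a given manifold~\cite{KP}. For orientable manifolds, Gompf's symplectic constructions~\cite{Gompf95} and Fintushel--Stern knot surgery~\cite{FS98} give infinite exotic families with any prescribed fundamental group; see~\cite{Park}. Recently Baykur~\cite{Baykur} obtained arbitrarily large finite families on nonorientable aspherical manifolds, building on Davis--Hayden--Huang--Ruberman--Sunukjian~\cite{DHHRS}. He asked whether a closed nonorientable $4$--manifold can carry infinitely many smooth structures~\cite[Question~7]{Baykur}.

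The orientable constructions do not carry over. They prescribe the fundamental group by gluing in simply connected pieces, such as rational elliptic surfaces, that contain spheres of negative square. In an orientation double cover each of these pieces occurs with both orientations, and the Seiberg--Witten invariants vanish; compare~\cite[Remark~8]{Baykur}. In~\cite{DHHRS,Baykur} the problem is avoided by using pieces that embed in the $4$--ball, and these have zero intersection form. We show that the whole difficulty can instead be confined to one summand, chosen once and for all. This answers Baykur's question not just for special examples, but over a nearly arbitrary nonorientable manifold:

\begin{thm}\label{thm:main}
There is a closed orientable smooth $4$--manifold $Q$ with the following property. Let $X$ be a closed nonorientable smooth $4$--manifold with orientation character $w$, and assume that
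\begin{equation}\label{eq:hyp}
w_2(X)\text{ is the reduction of a class in }H^2(X;\Z^w).\tag{$*$}
\end{equation}
Then for all sufficiently large $k$, the topological manifold $X\#Q\#k\CP$ admits infinitely many pairwise nondiffeomorphic smooth structures.
\end{thm}

The manifold $Q$ is the connected sum of an aspherical manifold and three copies of $S^1\x S^3$. Condition~\eqref{eq:hyp} holds for every $\mathrm{Pin}^+$ manifold, since then $w_2=0$. It also holds whenever $H_1(X)$ has no $2$-torsion, since the obstruction is an element of order at most two in $H^3(X;\Z^w)\cong H_1(X)$. It is preserved by connected sum with any orientable manifold.

\begin{cor}\label{cor:groups}
For every finitely presented group $G$ and every epimorphism $w\colon G\to\Z_2$, there is a closed $4$--manifold with fundamental group $G*\pi_1(Q)$, whose orientation character restricts to $w$ on $G$, and which admits infinitely many smooth structures.
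\end{cor}

Our method does not remove the summand $Q$, and the case of finite fundamental group remains open.

The proof occupies Section~\ref{sec:construction} and runs as follows. The orientation double cover of a surface bundle with a section is symplectic, so these bundles do not suffer from the problem above. Using a theorem of Galatius--Randal-Williams~\cite{GRW}, we represent the fundamental class of $X$ by such a bundle. After a fiber sum, all the unwanted fundamental group is normally generated by four symplectic tori, however complicated $X$ may be. Killing the groups of these tori requires a fixed collection of $2$-handles. We apply the cork modifications of Akbulut--Yasui~\cite{AY} to these handles twice, once for each orientation. The price is that the handles now end on a fixed homology sphere $N$ rather than on $S^3$. Davis's reflection trick~\cite{Davis} closes up this boundary, and it is the source of $Q$. As in~\cite{DHHRS,Baykur}, we then work in an infinite cover exhausted by boundary connected sums. Its compact subsets embed in closed symplectic manifolds, so knot surgery can be detected there by the adjunction inequality. Section~\ref{sec:remarks} contains a short addendum on connected sums of projective spaces, some remarks, and a question.

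\subsection*{Conventions and preliminary definitions}
Closed manifolds are connected, except for covers and embedded surfaces. We write $\cong$ and $\approx$ for diffeomorphism and homeomorphism, and $\Sigma_g$ for the closed oriented surface of genus $g$. The orientation double cover of $Y$, with its canonical orientation, is $\wt Y$. If $Y$ is oriented, then $\wt Y=Y\sqcup-Y$. A connected sum with a nonorientable manifold does not depend on the orientation of the other summand.

A \emph{weak filling} is a compact symplectic $4$--manifold whose boundary, possibly disconnected, has a positive contact structure on whose planes the symplectic form is positive. Attaching Weinstein $1$- and $2$-handles to a weak filling gives a weak filling~\cite{EH,Geiges}. Every connected weak filling embeds in a closed symplectic $4$--manifold~\cite{Eliashberg,Etnyre}. We can take the latter to have $b_2^+>1$, by first forming the boundary sum with a Stein domain with $b_2^+>1$.

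For a closed smooth $4$--manifold $Y$, let $c(Y)$ be the least integer $c\ge1$ such that the subspace of $H_2(\wt Y;\Q)$ generated by spherical classes is spanned by generically immersed spheres with at most $c$ double points each. This is a finite diffeomorphism invariant. Distinguishing infinitely many manifolds by the complexity of a generating set is an idea used by Yasui~\cite{Yasui}.

\section{The construction}\label{sec:construction}

Let $M$ be a closed $4$--manifold, and let $\Sigma\subset M$ be a disjoint union of closed oriented surfaces of positive genus, with a trivialized neighborhood $\Sigma\x D^2$. We call $(M,\Sigma)$ \emph{bisymplectic} if $\wt M$ has a symplectic form, compatible with its orientation, which is positive on the preimage of $\Sigma$. For oriented $M$ this asks for one form for each orientation.

The basic example is a surface bundle over $\Sigma_h$, $h\ge1$, whose structure group fixes a disk in the fiber, together with the section through the center of the disk. The fiber may be nonorientable. Indeed, each component of the orientation double cover is an oriented surface bundle with a section. Thurston's construction~\cite{Thurston} gives it a symplectic form, which is positive on the lifted sections once the base has large area.

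The usual handle decomposition of $\Sigma_g\x D^2$ has $2g$ $1$-handles and one $2$-handle. Surgery on the circles through the $1$-handles gives a simply connected manifold $R_g$ with the same boundary, built from a $0$-handle and $2g+1$ $2$-handles. Given $(M,\Sigma)$, let $M^*$ be the result of replacing each component $\Sigma_g\x D^2$ of $\Sigma\x D^2$ by $R_g$. Then $\pi_1(M^*)$ is the quotient of $\pi_1(M)$ by the normal closure of the groups of the components of $\Sigma$.

We start by replacing $X$ with a surface bundle. Put $G=\pi_1(X)$.

\begin{lem}\label{lem:bundle}
Let $X$ be as in Theorem~\ref{thm:main}. There are a surface bundle $E\to\Sigma_h$, $h\ge3$, whose structure group fixes a disk in the fiber $F$, and a map $f\colon E\to BG$, constant on the resulting neighborhood $S\x D^2$ of a section $S$, such that:
\begin{enumerate}
\item $f^*w=w_1(E)$, and $f_*[E]$ is the image of $[X]$ in $H_4(G;\Z^w)$;
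\item $f$ induces an isomorphism $\pi_1(E)/\nc{\pi_1(S)}\to G$.
\end{enumerate}
\end{lem}

\begin{proof}
We first arrange (1). If the image of $[X]$ is zero, take a product of oriented surfaces and the constant map.

In general, we may assume that $\chi(X)$ is even, after replacing $X$ by $X\#\CP$ if necessary. By~\eqref{eq:hyp} there is a plane bundle $\xi$ over $X$ with $w_i(\xi)=w_i(X)$ for $i=1,2$. The virtual bundle $TX-\xi$ is spin, so it is stably trivial over the $3$-skeleton. The remaining obstruction lies in $H^4(X;\Z)\cong\Z_2$. Its reduction is $w_4(TX-\xi)=w_4(X)$, which vanishes because $\chi(X)$ is even. Thus $TX$ and $\xi$ are stably isomorphic.

Let $\theta\colon\mathcal B\to BO(2)$ be the homotopy pullback of $w\colon BG\to B\Z_2$ along $w_1$. A $\theta$-structure on a surface is a map to $BG$, together with an identification of the orientation cover with the pullback of the double cover given by $w$. Let $MT\theta$ be the Thom spectrum of $-\theta$. By the Pontryagin--Thom construction, $(X,\xi)$ determines an element of $\pi_2(MT\theta)$. Its Hurewicz image is a class $\alpha\in H_2(\Omega^\infty MT\theta)$, and the composite
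\[
\sigma\colon H_2(\Omega^\infty MT\theta)\longrightarrow H_2(MT\theta)\cong H_4(\mathcal B;\Z^w)\longrightarrow H_4(G;\Z^w)
\]
sends $\alpha$ to the image of $[X]$. The map $\sigma$ is invariant under translation between components.

Let $\mathcal M$ be the moduli space of connected $\theta$-surfaces with two boundary circles, each carrying the structure of the boundary of a disk mapped to the base point of $BG$. It is a monoid under gluing. The space $\mathcal B$ is connected and $S^2$ admits a $\theta$-structure. Under these hypotheses, Galatius and Randal-Williams~\cite{GRW} prove that $\mathcal M$ is homotopy commutative and that the Pontryagin--Thom map $\mathcal M\to\Omega^\infty MT\theta$ is a group completion. By the group completion theorem~\cite{MS}, some translate of $\alpha$ comes from the second homology of a component of $\mathcal M$. Represent this class by a map from a closed oriented surface, and cap off the fibers with disks. We get a bundle $E$ and a map $f$, constant on the caps, with $f^*w=w_1(E)$ and $f_*[E]=\sigma(\alpha)$. This gives (1).

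The following two operations preserve (1). The first is a fiberwise connected sum, inside the fixed disk, with a fixed surface $F_1\to BG$ on which $w$ pulls back to $w_1(F_1)$. It changes $f_*[E]$ by a class that factors through $F_1$, hence by zero. The second is a fiber sum with $S^1\x M_\phi\to T^2$. Here $M_\phi$ is the mapping torus of a diffeomorphism $\phi$ of $F$ that fixes the disk and preserves $f_*\colon\pi_1(F)\to G$. This changes $f_*[E]$ by a class that factors through $M_\phi$, hence again by zero.

Using the first operation, make $\pi_1(F)\to G$ surjective. Since $G$ is finitely presented, the kernel is normally generated by finitely many immersed curves. They are two-sided, because $w$ vanishes on them. After an isotopy, they all meet the fixed disk and all their double points lie in it. Now add handles in the disk, mapped to the base point of $BG$. Use one handle to remove each double point, and one more for each curve to run over once. We obtain two-sided nonseparating simple closed curves. Together with the standard curves on the new handles, they normally generate the kernel of the new map $\pi_1(F)\to G$. Shrink the fixed disk so that it misses all these curves.

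For each of these curves $\gamma$, perform the second operation with the Dehn twist $\phi=t_\gamma$; this way of imposing relations is familiar from~\cite{ABKP}. Also use $\phi=\mathrm{id}$, if needed, to make $h\ge3$. The group $\pi_1(E)/\nc{\pi_1(S)}$ is the quotient of $\pi_1(F)$ by the relations $g=\phi_*(g)$, where $\phi$ runs over the monodromy. If $g$ crosses $\gamma$ exactly once, then $(t_\gamma)_*(g)g^{-1}$ is conjugate to $\gamma^{\pm1}$. So all our curves die in this quotient, which proves (2).
\end{proof}

The genus of $S$ depends on $X$. The next step trades $S$ for surfaces that do not.

\begin{lem}\label{lem:tori}
Let $X$ be as in Theorem~\ref{thm:main}. There is a bisymplectic pair $(M,\Sigma)$, with $\Sigma$ a union of four tori lying in an oriented open subset of $M$, such that
\[
M^*\#a\CP\cong X\#b\CP\quad\text{for some }a,b\ge0.
\]
\end{lem}

\begin{proof}
Take $E$ from Lemma~\ref{lem:bundle}. Split $\Sigma_h$ along a circle into a piece $\Sigma'$ of genus $2$ and a piece of genus $h-2$. Let $\phi$ be the identity on $\Sigma'$, and the monodromy of a fibered knot in $S^3$ on the other piece. We may take $\phi$ to preserve an area form $\omega_F$. The bundle $P=S^1\x M_\phi$ over $S^1_x\x S^1_y$ has the symplectic forms $\omega_F\pm dx\wedge dy$, one for each orientation.

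Let $a_1,b_1,a_2,b_2$ be standard curves on $\Sigma'$. In $\Sigma'\x S^1_x\x S^1_y\subset P$ consider the disjoint tori
\begin{gather*}
a_1\x S^1_x\x\{y_1\},\qquad b_1\x S^1_x\x\{y_2\},\\
a_2\x\{x_1\}\x S^1_y,\qquad b_2\x\{x_2\}\x S^1_y,
\end{gather*}
where $x_1\ne x_2$ and $y_1\ne y_2$. Orient them, give them the product framings, and call their union $\Sigma$. They are Lagrangian for both forms. They have product tori as algebraic duals, so they are linearly independent in homology. By~\cite[Lemma~1.6]{Gompf95}, a small perturbation of either form is positive on all four. A fiber $F_0$ disjoint from $\Sigma$ remains symplectic.

Let $M$ be the fiber sum of $E$ and $P$ along $S$ and $F_0$. Then $\wt M$ is the sum of $\wt E$ with $P$ and $-P$ along the two lifts of $S$. The symplectic sum theorem~\cite{Gompf95} shows that $(M,\Sigma)$ is bisymplectic.

The group of $P\setminus F_0$ is generated by $\pi_1(\Sigma_h)$ and by $x$ and $y$, with $y$ acting on $\pi_1(\Sigma_h)$ by $\phi_*$. Killing the groups of the four tori kills $x$, $y$ and $\pi_1(\Sigma')$. What is left is a quotient of the group of the open book with monodromy $\phi|_{\Sigma_h\setminus\Sigma'}$, which is $\pi_1(S^3)=1$. Hence $M^*$ is obtained from $E$ by replacing $S\x D^2$ with a simply connected manifold. By Lemma~\ref{lem:bundle}, $M^*$ has fundamental group $G$, orientation character $w$, and the same class in $H_4(G;\Z^w)$ as $X$.

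The manifolds $M^*\#\CP$ and $X\#\CP$ have nonspin universal covers, so they have the same normal $1$-type. Its bordism group is the $w$-twisted oriented bordism group of $BG$. By the Atiyah--Hirzebruch spectral sequence, the kernel of the map from this group to $H_4(G;\Z^w)$ is generated by $\CP$. So the two manifolds are bordant, possibly after adding another $\CP$ to one of them. By Kreck's theorem~\cite[Theorem~C]{Kreck99}, they then become diffeomorphic after connected sums with copies of $S^2\x S^2$. Since they are nonorientable and have a $\CP$ summand, each such sum is a sum with $2\CP$.
\end{proof}

We need two more families of pairs, one to vary the smooth structure and one to vary $k$. For $n\ge0$, fix a fibered knot $K_n\subset S^3$ of genus $n$. For $g=1,2$, let $E_{g,n}\to\Sigma_g$ be the $\Sigma_n$-bundle whose monodromy is that of $K_n$ along one standard generator and trivial along the others. With its section, it is bisymplectic. The manifold $E_{g,n}^*$ is simply connected, and computing Euler characteristics gives
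\begin{equation}\label{eq:betti}
b_2(E^*_{1,m})=2,\qquad b_2(E^*_{2,n})=4n+2 .
\end{equation}
The exterior of the section in $E_{1,m}$ is $S^1\x(S^3\setminus\nu K_m)$, which is $T^2\x D^2$ for $m=0$. Let $T$ be a parallel copy of the section in the interior of this exterior. It meets the fiber once, and the boundary of the fiber of the exterior is nullhomologous in $R_1$. So $T$ has intersection number $1$ with some class in $H_2(E_{1,m}^*)=\pi_2(E^*_{1,m})$.

Passing from $M$ to $M^*$ destroys the symplectic structures. The next lemma retains them, at the cost of leaving a boundary. Modifying $2$-handles to make them Stein goes back to~\cite{Gompf98,AM}. What matters for us is that the modified handles embed in the original ones, so that we can modify a second time.

\begin{lem}\label{lem:handles}
Let $L$ be a closed oriented $3$--manifold, and let $\xi_\pm$ be positive contact structures on $\pm L$. Let $H$ be a cobordism from $L$ to $S^3$ consisting of $2$-handles. Then there are a cobordism $H'$ from $L$ to a homology sphere $N$, and a compact contractible smooth $4$--manifold $C$ with $\partial C=N$, such that:
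\begin{enumerate}
\item $C$ embeds smoothly in $D^4$;
\item $H'\approx H\cup_{S^3}(C\setminus \mathrm{int}\,D^4)$ rel $L$ and $N$;
\item for each sign, $\pm H'$ can be extended along $N$, by a connected cobordism with nonempty outgoing boundary, to a cobordism consisting of Weinstein handles attached to $(\pm L,\xi_\pm)$.
\end{enumerate}
\end{lem}

\begin{proof}
We use the $W^+(p)$-modification of~\cite[Section~4]{AY}. It changes a handle diagram near one segment of the attaching circle $K$ of a $2$-handle, and introduces a $1$-handle and an auxiliary $2$-handle. The modification and the proofs of its properties are local. So it applies to any oriented cobordism $J$ consisting of $1$- and $2$-handles, and the result $J^+$ satisfies the following.
\begin{enumerate}
\item[(a)] If the attaching link is Legendrian, the modification can be done so that it stays Legendrian. The contact framing of $K$ then increases by $p$ relative to its handle framing, and the contact framing of the auxiliary handle exceeds its handle framing by $2$~\cite[Definition~4.6, Proposition~4.7]{AY}.
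\item[(b)] $J$ is recovered from $J^+$ by attaching an algebraically canceling pair of a $2$-handle and a $3$-handle~\cite[Proposition~4.5(1)]{AY}.
\item[(c)] A cork twist turns $J^+$ into a cobordism $J^-$ which is obtained from $J$ by attaching an algebraically canceling pair of a $1$-handle and a $2$-handle~\cite[Proposition~4.5(2)]{AY}. In particular $J^+\approx J^-$ rel boundary.
\end{enumerate}

Make the attaching link of $H$ Legendrian for $\xi_+$, and modify each $2$-handle with $p$ large. By (a), after adding zigzags, every handle framing is one less than the contact framing. The result $J$ therefore consists of Weinstein handles attached to $(L,\xi_+)$. Now regard $-J$ as a union of $1$- and $2$-handles attached to $(-L,\xi_-)$, and repeat the procedure on all of its $2$-handles. Call the result $-H'$. It consists of Weinstein handles attached to $(-L,\xi_-)$, and by (b) the cobordism $H'$ extends to $J$. This proves (3).

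By (b), $H'$ also extends to $H$. Cap off $H$ with $D^4$, and let $-C$ be the complement of $H'$. Turning the handles upside down, we see that $C$ is obtained from $D^4$ by successively attaching algebraically canceling pairs of $1$- and $2$-handles. In the product with an interval each pair cancels geometrically, because homotopic circles in $S^1\x S^3$ are isotopic. So $C\x I\cong D^5$. Thus $C$ is contractible and embeds in $S^4$, which proves (1).

Finally, apply (c) to one modification at a time. It shows that $H'$ is homeomorphic rel $L$ to $H\cup_{S^3}(\Delta\setminus\mathrm{int}\,D^4)$. Here $\Delta$ is obtained from $D^4$ by successively attaching algebraically canceling pairs, so it is contractible with boundary $N$. By Freedman's theorem~\cite{Freedman,FQ}, $\Delta\approx C$ rel boundary. This proves (2).
\end{proof}

We apply Lemma~\ref{lem:handles} three times, once and for all. For $g=1,2$, let $L_g=\Sigma_g\x S^1$, and let $H_g$ be $R_g$ minus its $0$-handle, turned upside down. For $\xi_\pm$ we take contact structures transverse to the circle factor, oriented by the projection to $\Sigma_g$. These exist by perturbing the product foliation~\cite{ET}. For $g=0$, let $L_0=S^3$ with its standard contact structures, and let $H_0$ be $\CP$ minus two balls. Denote the results by $H'_g$, $N_g$ and $C_g$. Put
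\[
N=4N_0\,\#\,5N_1\,\#\,N_2,
\]
and let $C$ be the corresponding boundary connected sum of the $C_g$. Then $C$ is contractible, $\partial C=N$, and $C$ embeds in $D^4$. None of this depends on $X$.

Now fix $X$, the pair $(M,\Sigma)$ of Lemma~\ref{lem:tori}, and integers $m,n\ge0$ and $1\le r\le4$. Let $U$ be the disjoint union of the exteriors of the chosen surfaces in $M$, $E_{1,m}$ and $E_{2,n}$. Using the given orientations near these surfaces, $\partial U$ consists of five copies of $L_1$ and one of $L_2$. Attach $H_1'$ or $H'_2$ to each of them. Take the disjoint union with $r$ copies of $D^4\cup H_0'$ and $4-r$ copies of $C_0$. This gives a manifold with seven components and ten oriented boundary components. Join the latter by nine $1$-handles, respecting their orientations, to get a connected manifold $V$ with $\partial V=N$. By Lemma~\ref{lem:handles}(2),
\begin{equation}\label{eq:splitting}
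V\approx M^*\,\#\,E^*_{1,m}\,\#\,E^*_{2,n}\,\#\,r\CP\,\#\,3(S^1\x S^3)\,\#\,C,
\end{equation}
by a homeomorphism which is the identity on $U$ and on $N$. The three copies of $S^1\x S^3$ appear because four of the boundary components come from $M$.

Call a compact oriented $4$--manifold \emph{admissible} if it embeds, preserving orientation, in the interior of a weak filling, in such a way that each of its boundary components can be joined to the boundary of the filling by an arc in the complement. Admissibility is preserved by disjoint unions. It is also preserved by attaching an oriented $1$-handle: run arcs from the feet to the boundary of the filling, and attach a Weinstein $1$-handle at their ends. Both $C$ and $-C$ are admissible, since they embed in $D^4$.

\begin{lem}\label{lem:admissible}
The manifold $\wt V$ is admissible. It remains so if either lift of the exterior $S^1\x(S^3\setminus\nu K_m)\subset U$ is replaced by $T^2\x D^2$.
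\end{lem}

\begin{proof}
The three pairs used to define $U$ are bisymplectic. By the symplectic neighborhood theorem, $\wt U$ has a symplectic form which restricts on each boundary component $\pm L_g$ to the pullback of an area form on $\Sigma_g$. This form is positive on $\xi_\pm$. So each component of $\wt U$ is a weak filling of these fixed contact structures. The same holds for $T^2\x D^2$ and for $D^4$, with either orientation.

To form $\wt V$, we attach $H'_g$ to each boundary component $L_g$ and $-H'_g$ to each boundary component $-L_g$. The result is admissible by Lemma~\ref{lem:handles}(3). It only remains to add copies of $\pm C_0$ and $1$-handles.
\end{proof}

We close up $V$ with the reflection trick. Choose a smooth flag triangulation of $N$, and let $\Gamma$ be the associated right-angled Coxeter group. Davis~\cite{Davis} constructs an oriented manifold $D$ with a proper smooth $\Gamma$-action, tiled by copies of $\pm C$ called chambers. The commutator subgroup of $\Gamma$ acts freely and preserves orientation. The quotient $Q_0$ is a closed orientable aspherical manifold; see~\cite[Section~3]{DHHRS}. Moreover, $D$ is exhausted by compact submanifolds, each diffeomorphic to the boundary connected sum of the chambers it contains~\cite[Lemma~3.2]{DHHRS}. These diffeomorphisms can be taken to be the identity on a slightly shrunken copy of each chamber~\cite[Proposition~2.2]{KLMM}. We define
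\[
Q=Q_0\,\#\,3(S^1\x S^3).
\]

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $a,b$ be as in Lemma~\ref{lem:tori}, and take $k$ so large that $j=k+a-b$ is at least $\max(a,5)$. Write $j=4n+4+r$ with $n\ge0$ and $1\le r\le4$. For $m\ge1$, let $Y_m$ be the closed smooth manifold obtained from $Q_0$ by removing one shrunken chamber and gluing in $V$.

The manifold $E^*_{1,m}\#E^*_{2,n}\#r\CP$ is smooth and simply connected. Its intersection form is odd and has rank $j$ by~\eqref{eq:betti}. It is indefinite, since $T$ is a nonzero class of square zero. By Freedman's theorem, this manifold is homeomorphic to a connected sum of $j$ copies of $\pm\CP$. As $M^*$ is nonorientable, \eqref{eq:splitting} gives
\[
Y_m\approx M^*\#j\CP\#Q\cong X\#Q\#k\CP
\]
for every $m$. We will show that
\begin{equation}\label{eq:bound}
c(Y_m)\ge m+1 .
\end{equation}
Since $c$ is a finite diffeomorphism invariant, this proves the theorem.

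Put $c=c(Y_m)$, and fix a lift of the torus $T\subset U$ to $\wt Y_m$. By~\eqref{eq:splitting}, this lift has intersection number $\pm1$ with a spherical class. So it has nonzero intersection number with some immersed sphere $A\subset\wt Y_m$ with at most $c$ double points.

Replace each lift to $D$ of the removed chamber by a copy of $V$. This gives a covering space of $Y_m$. Let $\widehat Y$ be its orientation double cover, which covers $\wt Y_m$. The sphere $A$ lifts to $\widehat Y$, and the preimage of $T$ is a disjoint union of tori. The lifted sphere must have nonzero intersection number with one of these tori, say $\widehat T$. Resolving double points, and adding trivial handles if necessary, we get an embedded surface $A'\subset\widehat Y$ of genus $c$ with $A'\cdot\widehat T\ne0$. The deck involution of $\widehat Y$ reverses orientation. After applying it to both surfaces if necessary, we may assume that $A'\cdot A'\ge0$.

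The exhaustion of $D$ gives a compact connected submanifold $\Omega\subset\widehat Y$ which contains $A'$ and the copy of $\wt V$ in which $\widehat T$ lies. It is obtained from disjoint copies of $\wt V$ and $\pm C$ by attaching $1$-handles. Let $\Omega_0$ be the result of replacing the copy of $S^1\x(S^3\setminus\nu K_m)$ that contains $\widehat T$ by $T^2\x D^2$. By Lemma~\ref{lem:admissible}, $\Omega_0$ is admissible. So it embeds in a closed symplectic manifold $Z$ with $b_2^+>1$, in which the core of $T^2\x D^2$ is symplectic and hence homologically essential. Undoing the replacement embeds $\Omega$ in a manifold $Z'$, obtained from $Z$ by knot surgery on this torus with $K_m$ or its mirror image.

Regard Seiberg--Witten invariants as elements of the group ring of $H_2$ modulo torsion. The knot surgery formula for an essential torus~\cite{FS98,FS09,Taubes01} gives
\[
SW_{Z'}=SW_Z\cdot\Delta_{K_m}(t^2),\qquad t=[\widehat T].
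\]
By Taubes's theorems~\cite{Taubes94,Taubes95}, $SW_Z\neq0$. The polynomial $\Delta_{K_m}(t^2)$ has breadth $4m$, because $K_m$ is fibered of genus $m$. Restrict the formula to a coset of $\Z[\widehat T]$ on which $SW_Z$ is nonzero. We find two basic classes $\kappa_1,\kappa_2$ of $Z'$ with $\kappa_1-\kappa_2=d[\widehat T]$ modulo torsion, for some $d\ge4m$.

The surface $A'\subset Z'$ is homologically essential and has positive genus and nonnegative square. The adjunction inequality~\cite{KM,MST} gives $|\kappa_i\cdot A'|\le2c-2$ for $i=1,2$. Therefore
\[
4m\le d\,|\widehat T\cdot A'|=|(\kappa_1-\kappa_2)\cdot A'|\le4c-4,
\]
which is~\eqref{eq:bound}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:groups}]
Thicken a finite presentation complex of $G$ to a $5$-dimensional handlebody whose tangent bundle is stably the line bundle determined by $w$. Its boundary $X$ has fundamental group $G$, orientation character $w$, and $w_2(X)=0$. Apply Theorem~\ref{thm:main}.
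\end{proof}

\section{Final remarks}\label{sec:remarks}

Infinite covers also sharpen the classical invariants. These see only the parity of the number of exotic summands in a connected sum~\cite[Remark~8]{Baykur}, but a suitable cover isolates each summand. This gives arbitrarily large finite families on very familiar manifolds. We have not seen the following observation recorded.

\begin{addendum}\label{add:rp}
The connected sum of $k$ copies of $\RP^4$ admits at least $k+1$ pairwise nondiffeomorphic smooth structures.
\end{addendum}

\begin{proof}
Let $R$ be a Cappell--Shaneson manifold~\cite{CS}. It is homeomorphic to $\RP^4$~\cite{Ruberman}. Its $\mathrm{Pin}^+$ structures represent $\pm9$ in $\Omega_4^{\mathrm{Pin}^+}\cong\Z_{16}$, whereas those of $\RP^4$ represent $\pm1$~\cite{Stolz,KT}. Consider the manifolds $iR\#(k-i)\RP^4$ for $0\le i\le k$.

Conjugacy classes of subgroups of order two in the fundamental group correspond to the summands. The cover associated with a summand consists of a punctured copy of that summand, with a tree of punctured homotopy spheres attached. Suppose two of our manifolds with different $i$ were diffeomorphic. Then the cover associated with some summand $R$ would be diffeomorphic to the cover associated with some summand $\RP^4$. By compactness, a punctured $R$ would embed in $\RP^4\#\Sigma$ for a homotopy sphere $\Sigma$, inducing an isomorphism on $\pi_1$. Its complement would be simply connected with Euler characteristic $1$. So $R\#\Sigma'\cong\RP^4\#\Sigma$ for another homotopy sphere $\Sigma'$. This is impossible, since homotopy $4$--spheres are spin nullbordant.
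\end{proof}

\begin{rmk}[The summands are only topological]
None of the manifolds $Y_m$ has a smooth $\CP$ summand. Such a summand would give an embedded sphere of square $+1$ in $\widehat Y$. By Lemma~\ref{lem:admissible}, this sphere would lie in a closed symplectic manifold with $b_2^+>1$, which is impossible. Also, the $Y_m$ have nonspin universal covers, so they lie in a single stable diffeomorphism class~\cite{KP}. The bordism invariants cannot tell them apart.
\end{rmk}

\begin{rmk}[The hypothesis on $w_2$]
Condition~\eqref{eq:hyp} is used only to represent the class of $X$ in $H_4(G;\Z^w)$ by a surface bundle over an oriented base. It fails for $\RP^2\x\RP^2$, where $w_3\ne0$. We do not know whether it can be dropped from Theorem~\ref{thm:main}. The manifolds used for Corollary~\ref{cor:groups} represent zero in $H_4(G;\Z^w)$, so the corollary does not depend on~\cite{GRW}.
\end{rmk}

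The summand $Q$ enters because we have no way to cap off $N$ that is compatible with both orientations. The reflection trick avoids the need for a cap by pushing the boundary to infinity in a cover, and this requires an infinite fundamental group. So the following remains open.

\begin{question}
Can $Q$ be omitted from Theorem~\ref{thm:main}? In particular, does $\RP^4\#k\CP$ admit infinitely many smooth structures for some $k$?
\end{question}

\end{document}
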